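\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
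\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Tautological rings and destabilisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find all relations in the tautological ring, fixing a point or a disc, of $\#^g S^n\times S^n$, for every genus $g$ and every odd $n\geq 3$. For even $n\geq 4$ we do the same modulo the nilpotent ideal generated by the signature classes.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

\subsection{Tautological rings}

Let $P=H^*(B\SO(2n);\bQ)=\bQ[e,p_1,\ldots,p_{n-1}]$, with $p_n=e^2$ and $p_i=0$ for $i>n$. A smooth bundle $\pi:E\to B$ of closed oriented $2n$-manifolds has a class $\kappa_c=\int_\pi c(T_\pi E)$ for each $c\in P$. Given a section $\star$, one may also restrict $c(T_\pi E)$ to it, obtaining a class $c_\star$. For a manifold $W$ the universal such classes generate the \emph{tautological rings}
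$$R^*(W),\qquad R^*(W,\star),\qquad R^*(W,D^{2n}).$$
These are subrings of the rational cohomology of $B\Diff^+(W)$ and of its variants fixing a point or a disc. The basic problem about them is to find the relations among their generators. We treat this problem for the higher-dimensional analogues of surfaces,
$$W_g=\#^g S^n\times S^n.$$

\vspace{1ex}

\noindent\textbf{Context.} For $n$ odd Grigoriev \cite{Gri} found relations which make $R^*(W_g)$ finitely generated when $g>1$, and Galatius, Grigoriev, and Randal-Williams \cite{GGRW} computed the three rings modulo nilpotents. For $n$ even Randal-Williams proved finite generation \cite{RWPhen}, and bounded Krull dimensions from below by constructing surjections $R^*(W_{g+1},\star)\to R^*(W_g,\star)$ \cite{RWStab}. Prigge \cite{Prigge} has obtained relations for other manifolds from rational homotopy theory and the family signature theorem, and Baraglia \cite{Bar} has computed the rings of $\mathbb{CP}^2$ and $\mathbb{CP}^2\#\mathbb{CP}^2$. In degrees small compared with $g$, Kupers and Randal-Williams \cite{KRW1,KRW2} have described the whole cohomology of the Torelli group of $W_g$ in tautological terms. Outside this range the main source of lower bounds has been Lie group actions, which cannot detect nilpotent classes. Yet for $n$ odd every class of positive degree in $R^*(W_g,D^{2n})$ is nilpotent. We know of no computation in the literature of any of the three rings with $g\geq1$ and $n\geq3$.

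\subsection{Main results}

Let $V=H^n(W_g;\bQ)$, placed in degree $n$; the Koszul sign rule applies throughout. Let $\GG$ be the algebraic group of isometries of the intersection form $\langle-,-\rangle$, and let $\omega=\sum\omega'\otimes\omega''\in V\otimes V$ be determined by $\sum\langle a,\omega'\rangle\omega''=a$. Define a graded-commutative $\bQ$-algebra $\sK$ with $\GG$-action by the generators
$$
\begin{array}{c|ccccc}
\text{generator}&\eps&\kappa(a,b,c)&u_i&\theta_i(a)&w_i\\ \hline
\text{degree}&2n&n&4i&4i-n&4i-2n
\end{array}
$$
for $1\leq i<n$ and $a,b,c\in V$. These are multilinear and graded-symmetric in their arguments, and those of degree $\leq0$ are zero. The only further relation is that
\begin{equation}\label{eq:assoc}
\sum\kappa(a,b,\omega')\,\kappa(\omega'',c,d)-\eps\langle a,b\rangle\langle c,d\rangle
\end{equation}
is graded-symmetric in $a,b,c,d$. On the free $\sK$-module $A=\sK\otimes(\bQ 1\oplus V\oplus\bQ\mu)$, with $|\mu|=2n$, define a product with unit $1$ by
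\begin{equation}\label{eq:product}
ab=\sum\kappa(a,b,\omega')\omega''+\langle a,b\rangle(\mu-\eps),\qquad \mu a=0,\qquad \mu^2=\eps\mu.
\end{equation}
Write $\int:A\to\sK$ for the coefficient of $\mu$, and map $P$ to $A$ by
\begin{equation}\label{eq:classes}
e=\sum\omega'\omega''+2\mu-\eps,\qquad p_i=u_i+\sum\theta_i(\omega')\omega''+w_i(\mu-\eps).
\end{equation}
This gives invariants $\kappa_c=\int c$ and $c_\star=\int c\mu$ in $\sK^\GG$. We write $(\kappa_\cL)$ for the ideal generated by the \emph{signature classes} $\kappa_{\cL_i}$ with $4i>2n$, where $\cL_i$ is the Hirzebruch class.

The algebra $A$ is the universal form of the cohomology of the total space of a $W_g$-bundle with a section. In Section \ref{sec:Frob} we use this to define homomorphisms
$$\sK/(\kappa_\cL)\lra H^*(B\Tor(W_g,\star);\bQ)\quad\text{and}\quad \sK^\GG\lra R^*(W_g,\star),$$
where $\Tor(W_g,\star)\leq\Diff^+(W_g,\star)$ is the subgroup acting trivially on $V$.

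\begin{theorem}\label{thm:A}
For all $n\geq3$ and $g\geq0$ the map $\sK/(\kappa_\cL)\to H^*(B\Tor(W_g,\star);\bQ)$ is injective, and
$$R^*(W_g,\star)/(\kappa_\cL)\cong\sK^\GG/(\kappa_\cL).$$
The same holds fixing a disc, with $\sK$ replaced by $\sK_D=\sK/(\eps,u_1,\ldots,u_{n-1})$.
\end{theorem}

When $n$ is odd we can also account for the signature classes. Define $\lambda_j\in\sK^\GG$, of degree $2j$, by
$$1+\lambda_1+\lambda_2+\cdots=\exp\Big(\sum_{j\geq 1\text{ odd}}\frac{(j-1)!}{2^{j+1}}\,\kappa_{\cL_{(n+j)/2}}\Big).$$

\begin{theorem}\label{thm:B}
For all odd $n\geq3$ and all $g\geq0$ there are isomorphisms
\begin{align*}
R^*(W_g,\star)&\cong\sK^\GG/(\lambda_j \mid j\geq\max(g,1)),\\
R^*(W_g,D^{2n})&\cong\sK_D^\GG/(\lambda_j \mid j\geq\max(g,1)).
\end{align*}
\end{theorem}

\begin{remark}\
\begin{enumerate}[(i)]
\item Unless $n$ is odd and $g=1$ we have $\chi(W_g)\neq0$, so by transfer $R^*(W_g)$ is the subring of $R^*(W_g,\star)$ generated by the $\kappa_c$. Theorem \ref{thm:B} then determines this ring too.
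\item The signature classes are pulled back from an arithmetic group, so they generate a nilpotent ideal. For $n$ even we do not determine this ideal.
\item For $n=1$ the ring $\sK^\GG$ is the algebra of symplectic invariants by which Morita studies the tautological ring of the moduli space of curves \cite{Morita}. Our proof says nothing for $n\leq2$, as it uses disjunction in codimension $\geq3$.
\end{enumerate}
\end{remark}

The difficulty is to show that there are no further relations. In Section \ref{sec:General} we use configuration space integrals to construct an algebra of graphs which maps both to differential forms on $B\Tor(W_g,\star)$ and to $\sK$. In Section \ref{sec:A} we show that the first map loses no information once the signature theorem is imposed. For large genus this follows from \cite{KRW1,KRW2}. We descend to genus $g$ by making the integrals strictly compatible with many commuting stabilisations and applying multiple disjunction \cite{GK}. In Section \ref{sec:B} we restore the monodromy.

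\begin{example}
For $g=0$ we have $\sK=\bQ[\eps,u_i,w_i]$ and $(\kappa_\cL)=(w_i)$, which recovers $R^*(S^{2n},\star)=P$.
\end{example}

\begin{example}
Let $n\geq 3$ be odd and $g=1$. Then $\kappa(a,b,c)=0$, the signature classes with $i<n$ eliminate the $w_i$, and what remains is the invariant theory of $\mathrm{SL}_2$ on an exterior algebra. Thus $R^*(S^n\times S^n,D^{2n})$ is generated by the $x_{ij}=\kappa_{p_ip_j}$ with $n/4<i,j<n$, subject only to
$$x_{ij}x_{kl}+x_{ik}x_{jl}+x_{il}x_{jk}=0\qquad\text{and}\qquad\sum_{i\leq j,\ i+j=r}c_{ij}x_{ij}=0\quad(r\geq n),$$
where $c_{ij}$ is the coefficient of $p_ip_j$ in $\cL_{i+j}$.
\end{example}

\begin{example}
For odd $n\geq 3$ and any $g$ the product $\prod_{n/4<i<n/2}(\kappa_{p_i^2})^g$ is non-zero in $R^*(W_g,D^{2n})$. Indeed, setting $\kappa(a,b,c)=0$, and $\theta_i=0$ for $i>n/2$, maps $\sK_D/(\kappa_\cL)$ onto the exterior algebra on the remaining $\theta_i(a)$, and this product maps to its top class.
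\end{example}

\section{The general construction}\label{sec:General}

\subsection{Frobenius algebras}\label{sec:Frob}

For $x\in A$ put $x_\star=\int x\mu$. This is multiplicative in $x$ and $x\mu=x_\star\mu$, so associativity need only be checked on elements $a,b,c\in V$. The pairing $\int xy$ is perfect, with inverse $\Delta=\omega+\mu\otimes1+1\otimes\mu-\eps$. Pairing $(ab)c$ with $1$, $\mu$, and $d\in V$ gives $\kappa(a,b,c)$, $0$, and \eqref{eq:assoc}. These are all graded-symmetric, so $A$ is associative. The formula for $\Delta$ says that
\begin{equation}\label{eq:contract}
\textstyle\int xy=\sum(\int x\omega')(\int\omega''y)-\eps(\int x)(\int y)+x_\star\int y+(\int x)y_\star.
\end{equation}

Let $\pi:E\to B$ be an oriented $W_g$-bundle with a section and with trivialised fibrewise cohomology. Each $a\in V$ has a unique lift to $H^n(E)$ vanishing on the section. If $\mu$ is the class dual to the section, then $H^*(E)$ is a free $H^*(B)$-module on $1$, $V$, and $\mu$. We have $\mu a=0$, $\mu^2=e_\star\mu$, and $\int_\pi ab=\langle a,b\rangle$, so the product is given by \eqref{eq:product} with $\eps=e_\star$ and $\kappa(a,b,c)=\int_\pi abc$. The class of the fibrewise diagonal is inverse to the pairing, so it is $\Delta$, and its restriction to the diagonal is the Euler class. Hence \eqref{eq:classes} holds with $u_i=(p_i)_\star$, $\theta_i(a)=\int_\pi p_ia$, and $w_i=\int_\pi p_i$. These vanish in degree zero as $W_g$ is stably parallelisable. We obtain a homomorphism $\sK\to H^*(B;\bQ)$.

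For arbitrary monodromy the same argument applies with coefficients in the local system of algebras $\mathcal{O}(\GG)$, and taking invariants gives $\sK^\GG\to H^*(B;\bQ)$. By the first fundamental theorem of invariant theory, $\sK^\GG$ is spanned by products of generators whose arguments are contracted in pairs with $\omega$. Equations \eqref{eq:contract} and \eqref{eq:classes} remove these contractions one at a time, so $\sK^\GG$ is generated by the $\kappa_c$ and $c_\star$. It therefore surjects onto $R^*(W_g,\star)$, and $\sK_D^\GG$ surjects onto $R^*(W_g,D^{2n})$.

Let $G\leq\GG(\bQ)$ be the image of $\Diff^+(W_g,\star)$, an arithmetic group. Let $\sigma_i\in H^{4i-2n}(BG;\bQ)$ be the class whose value on a stably framed closed manifold $X\to BG$ is the twisted signature $\sign(X;V)$. The family signature theorem \cite{Atiyah,Meyer} says that $\kappa_{\cL_i}=\sigma_i$, so this class vanishes on $B\Tor(W_g,\star)$. For $n$ odd it also gives $\sigma_i=\pm2^{j+1}\mathrm{ch}_j(\mathbb{E})$, where $j=2i-n$, $\mathbb{E}$ is the Hodge bundle, and the sign is independent of $j$. Thus $\lambda_j$ maps to $\pm c_j(\mathbb{E})$, which vanishes rationally for $j\geq\max(g,1)$ \cite{vdG}. It remains to prove injectivity in both theorems, and for this we extend scalars to $\bR$ from now on.

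\subsection{Configuration space integrals}

We write $\Omega(X)$ for the smooth forms on a simplicial set $X$. The commutative dg algebras we construct are free, on generators filtered so that the differential of each involves only earlier ones. Generators of degree $\leq0$ are allowed. For such an algebra $\cA$, maps $\cA\to\Omega(X)$ are the same as maps from $X$ to the Kan complex $\langle\cA\rangle=\mathrm{Hom}(\cA,\Omega(\Delta^\bullet))$. Let $z$ be an augmentation, with complex of indecomposables $Q_z\cA$. Replacing forms on $S^1$ by their cohomology identifies the loop space of $\langle\cA\rangle$ at $z$, naturally in $\cA$, with the simplicial vector space of chain maps $Q_z\cA\to\Omega(\Delta^\bullet)\otimes\tilde H^*(S^1)$. In particular $\pi_k(\langle\cA\rangle,z)=H^k(Q_z\cA)^\vee$ for $k\geq1$.

The next construction follows Kontsevich \cite{Kon}, Bott--Cattaneo \cite{BC}, and Campos--Willwacher \cite{CW}; see also \cite{CDIW}. Let $\psi$ be the standard $\SO(2n)$-equivariant angular form on $S^{2n-1}$, normalised by $d\psi=e$ in the Cartan model. For a bundle $E\to X$ let $C_2(E)$ be the oriented blow-up of $E\times_XE$ along the diagonal.

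\begin{definition}
A \emph{datum} on an oriented $W_g$-bundle $E\to X$, with a section and trivialised cohomology, consists of
\begin{enumerate}[(i)]
\item a metric and compatible connection on $T_\pi E$, which turn elements of $P$ into forms on $E$ and $\psi$ into a form on the sphere bundle $\partial C_2(E)$,
\item closed forms $\alpha(a)\in\Omega^n(E)$, linear in $a\in V$, which represent $a$ on each fibre and pull back to zero along $\star$,
\item a closed form $\nu\in\Omega^{2n}(E)$ and a symmetric form $\eta\in\Omega^{2n-1}(C_2(E))$ such that
$$d\eta=\sum\alpha(\omega')_1\alpha(\omega'')_2+\nu_1+\nu_2\quad\text{and}\quad\eta|_{\partial C_2(E)}=\psi+\beta$$
for some $\beta\in\Omega^{2n-1}(E)$. Subscripts denote pullback from the two factors.
\end{enumerate}
\end{definition}

Note that $d\beta=\sum\alpha(\omega')\alpha(\omega'')+2\nu-e$, and so $d\beta_\star=2\nu_\star-e_\star$.

\begin{lemma}\label{lem:extend}
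For a bundle over $\Delta^p$, any datum over $\partial\Delta^p$ extends.
\end{lemma}
\begin{proof}
The metric and connection extend. The obstruction to extending $\alpha(a)$ lies in $\tilde H^{n+1-p}(W_g)$. This is non-zero only for $p=1$, when the obstruction is $a-a=0$. Now extend $\nu$ arbitrarily, and extend $\eta$ to a symmetric form with the required behaviour on $\partial C_2(E)$. The forms on $C_2(E)$ whose boundary values are pulled back from $E$ compute $H^*(E\times_XE)$. So the failure of the equations for $d\nu$ and $d\eta$ defines a class in $H^{2n-p}$ of the cone of
$$H^*(W_g)\lra H^*(W_g\times W_g)^{\Sigma_2},\qquad x\longmapsto x_1+x_2,$$
and they can be corrected if this class vanishes. The map is injective, and is surjective in degrees $<2n$, which deals with $p>0$. For $p=0$ the class is that of $[\Delta]-\omega$, which lies in the image.
\end{proof}

Let $T^\star$ be the simplicial set of bundles over simplices with structure group $\Tor(W_g,\star)$, equipped with a datum. By the lemma $T^\star\simeq B\Tor(W_g,\star)$. The group $G$ acts freely on it by changing the trivialisation of cohomology, and $T^\star/G\simeq B\Diff^+(W_g,\star)$.

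Let $\cF$ be spanned by graphs, possibly disconnected and with loops, having one distinguished vertex $\star$ and any number of ordinary vertices. Each vertex is labelled by an element of $P\otimes\mathrm{Sym}(V\oplus\bR\nu)$. We call labels in $V$ \emph{hairs}, and set a graph to zero if it has a hair at $\star$. An ordinary vertex has degree $-2n$, and an edge from $i$ to $j$ is a variable $x_{ij}=x_{ji}$ of degree $2n-1$. Edges therefore anticommute, and graphs with a multiple edge vanish. Gluing at $\star$ makes $\cF$ a graded-commutative algebra.

Assign $\eta$ to each non-loop edge, $\beta$ to each loop, and the evident form to each label. Integrating over the fibrewise Fulton--MacPherson space of positions of the ordinary vertices gives a $G$-equivariant algebra map $I:\cF\to\Omega(T^\star)$.

To describe $dI$ we use two kinds of operator. The derivation $\cut$ replaces an edge $x_{ij}$ by the label $\omega_{ij}+\nu_i+\nu_j$. If $\xi$ is a $P$-valued function on connected unlabelled graphs with at least one edge, we put
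$$L_\xi\Gamma=\sum_{\gamma\subset\Gamma}\pm\,\xi(\gamma)\cdot\Gamma/\gamma.$$
Here $\gamma$ runs over non-empty connected sets of edges, $\xi(\gamma)$ multiplies the label of the collapsed vertex, and the sign comes from moving the edges of $\gamma$ to the front. Such functions form Kontsevich's graph Lie algebra $\mathfrak{g}$ over $P$, and $L$ is an action of $\mathfrak{g}$ which commutes with $\cut$ in the graded sense.

Define $m\in\mathfrak{g}$ as follows. If $\gamma$ has no loops, $m(\gamma)$ is the equivariant integral of the product of one $\psi$ for each edge, over the configurations of the vertices of $\gamma$ in $\bR^{2n}$ modulo translation and scaling. We orient so that the single edge has value $1$. The single loop has value $e$, and other graphs with a loop have value $0$. Then
\begin{equation}\label{eq:Stokes}
dI=I\circ(\cut-L_m).
\end{equation}
This is Stokes' theorem. Differentiating the integrand gives $\cut$ and the single-loop terms. On the face where a set of vertices collide, each edge between them restricts to $\psi+\beta$. Expanding the product, the edges carrying $\psi$ form a subgraph $\gamma$, and the others become loops of $\Gamma/\gamma$. If $\gamma$ does not connect the colliding vertices, then its integral vanishes, as the integrand comes from a space of smaller dimension.

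\subsection{Removing the hidden faces}

Let $m_0\in\mathfrak{g}$ agree with $m$ on the single edge and the single loop, and vanish otherwise. We use the following computation, which underlies the formality of the framed little $2n$-discs operad.

\begin{theorem}[Khoroshkin--Willwacher {\cite[\S7]{KW}}]
The Maurer--Cartan elements $m$ and $m_0$ are gauge equivalent: $m=\exp(\mathrm{ad}\,\xi)\,m_0$ for some $\xi\in\mathfrak{g}$ of degree zero which vanishes on trees.
\end{theorem}

Call a graph \emph{reducible} if it is the union of two subgraphs, each having an edge, which meet in a single vertex. Both $m_0$ and $m$ vanish on reducible graphs, the latter because the two parts can be scaled independently. Functions with this property form a Lie subalgebra of $\mathfrak{g}$. In each positive first Betti number its inclusion is a quasi-isomorphism for the usual graph differential, by \cite{CGV} and \cite[Proposition 3.4, Appendix F]{Wil}. By the Goldman--Millson theorem, for the filtration by first Betti number, we may therefore choose $\xi$ in this subalgebra. We fix such a $\xi$. Then $L_\xi$ is a locally nilpotent derivation of $\cF$, and \eqref{eq:Stokes} shows that $I\circ\exp(L_\xi)$ is a map of dg algebras when $\cF$ is given the differential $\cut-L_{m_0}$.

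Let $\cG$ be the free graded-commutative $\bR[\eps]$-algebra on connected graphs with only ordinary vertices, no loops, and no labels except hairs. Embed it in $\cF$ by
$$\iota(\eps)=2\nu_\star,\qquad\iota(x_{ij})=x_{ij}-x_{i\star}-x_{j\star}.$$
The \emph{valence} of a vertex counts both edges and hairs.

\begin{lemma}
The subalgebra $\cG$ is preserved by $\cut-L_{m_0}$. The induced differential $\delta$ is the signed sum, over edges $x_{ij}$, of the following terms: replace the edge by $\omega_{ij}-\eps$; subtract its contraction; and for each univalent endpoint, add the graph with that endpoint and the edge deleted.
\end{lemma}
\begin{proof}
We have $\cut(\iota x_{ij})=\omega_{ij}-2\nu_\star$, and contracting $x_{ij}$ commutes with $\iota$. Contracting $x_{i\star}$ kills any hair at $i$, and turns any other factor $x_{ik}-x_{k\star}$ into zero. It therefore contributes only when $i$ is univalent.
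\end{proof}

Put $\cB=\cG\otimes\bR[u_i,\theta_i(a),w_i]$, where the second factor is free graded-commutative on those of the listed generators having positive degree, with zero differential. There are equivariant maps of dg algebras
$$\sK\overset{\ev}\longleftarrow\cB\overset{\Phi}\lra\Omega(T^\star).$$
The map $\Phi$ is $I\circ\exp(L_\xi)\circ\iota$ on $\cG$, and sends the other generators to the forms $(p_i)_\star$, $\int_\pi p_i\alpha(a)$, and $\int_\pi p_i$. The map $\ev$ kills graphs with an edge, sends a vertex with hairs $a_1,\ldots,a_k$ to $\int a_1\cdots a_k$, and fixes the other generators. It is a chain map by \eqref{eq:contract}. Edgeless elements $x\in\cB$ are cocycles, they surject onto $\sK$, and $\Phi(x)$ represents the class assigned to $\ev(x)$ in Section \ref{sec:Frob}.

\subsection{Stable graphs}

Call a graph in $\cG$ \emph{stable} if all its vertices have valence $\geq3$. Such graphs span a dg subalgebra $\cG^\st\subset\cG/(\eps)$, and we put
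$$\cB^\st=\cG^\st\otimes\bR[\theta_i(a),w_i]\subset\cB/(\eps,u_i).$$
Each vertex of a stable graph contributes at least $3(n-\frac12)-2n>1$ to its degree, so $\cB^\st$ is connected and of finite type. A connected stable graph with first Betti number $b$ and $k$ hairs has $E\leq 3b-3+k$ edges, so its degree is
\begin{equation}\label{eq:degree}
n(2b-2+k)-E\geq(n-1)k-2n+3.
\end{equation}
Let $z_0$ be the augmentation given by $\ev$ followed by $\sK\to\bR$.

\begin{lemma}\label{lem:stable}\mbox{}
\begin{enumerate}[(i)]
\item The complex $Q=Q_{z_0}(\cG/(\eps))$ is the sum of a complex in degrees $\leq0$ and a complex containing $Q\cG^\st$ as a quasi-isomorphic subcomplex.
\item An augmentation of $\cG/(\eps)$ which agrees with $z_0$ on edgeless graphs lies in the path component of $z_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The complex $Q$ is spanned by connected graphs. Its differential cuts non-separating edges and contracts edges, with two cancellations. Contraction at a univalent vertex cancels against its deletion. Contraction at a bivalent vertex with a hair cancels against cutting off that vertex and applying $z_0$. Hence the graphs with all valences $\leq2$ span a summand. Such a graph with $E$ edges has degree $\leq-E$.

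Filter the complementary summand by the first Betti number plus the number of vertices of valence $\geq3$. The associated graded is a sum of coinvariants, under finite groups, of tensor products of complexes, one for each string of bivalent vertices. The complex of a string has one generator for each possible number $k$ of edges, and there are four cases.
\begin{itemize}
\item A string joining two distinct vertices of valence $\geq3$ has $k\geq1$. For $k\geq2$ its differential is an alternating sum of $k$ equal terms, so only $k=1$ survives.
\item A string returning to its starting vertex is the same but with $k\geq2$, so is acyclic.
\item A string ending in a hair has $k\geq0$. For $k\geq1$ there are $k-1$ terms, so only $k=0$ survives.
\item A string ending in a univalent vertex is the same but with $k\geq1$, so is acyclic.
\end{itemize}
Exactly the stable graphs survive, proving (i).

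Let $Q_0\subset Q$ be the edgeless part. By the above it spans $H^0(Q)$, and it vanishes in degree $1$, so $H^0(Q/Q_0)=0$. The augmentations in (ii) are the Maurer--Cartan elements of the dg Lie algebra dual to $Q/Q_0$. This is complete for the number of edges, which both its differential and its bracket raise by one. The lowest term of a Maurer--Cartan element is a cocycle, hence a coboundary, and can be removed by a gauge transformation. Iterating, we obtain a convergent gauge equivalence with $z_0$, and hence a path.
\end{proof}

\section{Proof of Theorem \ref{thm:A}: Destabilisation}\label{sec:A}

Fix a degree $k_0\geq2$. Choose $N\geq3$ with $(n-2)N\geq k_0+2n$, put $J=k_0+N+2$, and write $[N]=\{1,\ldots,N\}$. A large genus $h$ will be chosen in Proposition \ref{prop:large}.

\subsection{A cube of stabilisations}

Write $S^{2n}=\bR^{2n}\cup\{\star\}$, write points of $\bR^{2n}$ as $x=(x',x'')\in\bR^2\times\bR^{2n-2}$, and put $r(x)=\sqrt{1+|x''|^2}$. Let $q_0=0$ and let $q_1,\ldots,q_N\in\bR^2$ be the vertices of a regular polygon centred at $0$. For $S\subset[N]$ let $Z_S$ be the union of $q_0$ and the segments $[q_0,q_i]$ with $i\in S$. Choose a $2n$-disc $D_0$ around $q_0$ and disjoint $2n$-discs $D_i$, attached to $\partial D_0$ and running along these segments, so that
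$$D_S=D_0\cup\bigcup_{i\in S}D_i$$
is a disc lying within distance $1$ of $Z_S$. Let $b_i\subset\mathrm{int}\,D_i$ be a small ball around $q_i$. Define
$$\rho_i(x)=\min\big(J+3,\ \max(\mathrm{dist}(x',Z_{[N]\setminus i}),\,r(x))\big),\qquad\rho_i(\star)=J+3.$$
Then $\rho_i\leq2$ on $D_{[N]\setminus i}$, and we take the polygon so large that $\rho_i=J+3$ on $b_i$. Let $\bB$ be a ball about $0$, of radius $R\geq10$, containing $D_{[N]}$ and all points where some $\rho_i<J+3$.

Metrics on fixed manifolds will be induced by embeddings in $\bR^{2n+1}$. Their connections are then pulled back from the round sphere by the Gauss map, so their Pontrjagin forms vanish. Give $S^{2n}$ such a metric which is Euclidean for $|x|\leq R+1$.

\begin{lemma}\label{lem:sphere}
There is a datum $(\nu_0,\eta_0)$ on $S^{2n}$, with $\nu_0=0$ on $\bB$, such that
\begin{enumerate}[(i)]
\item $\eta_0(x,y)=0$ if $x,y\in\bB$ and $|x'-y'|\geq1$,
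\item $\eta_0(x,y)$ has degree at most $2$ in $y$ if $\rho_i(x)\geq\rho_i(y)+1$ for some $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a smooth $\phi:\bR\to[0,1]$ which is $0$ on $(-\infty,-1]$ and $1$ on $[-\frac12,\infty)$, and put
$$F(x,y)=\big(x'-y',\ \phi(r(x)-r(y))\,x''-\phi(r(y)-r(x))\,y''\big).$$
This is antisymmetric, equals $x-y$ near the diagonal, and vanishes only on the diagonal. The angular form on $\bR^{2n}\setminus0$ is exact near the set $\{v: |v'|\geq1,\ |v''|\leq4R\}\simeq S^1$. So there is a closed form $\tau$, invariant under $-1$, which vanishes on this set and agrees with the angular form near $0$.

Consider $F^*\tau$ for $|y|<R+1$. It satisfies (i). If $r(x)\geq r(y)+1$ then $F=(x'-y',x'')$, so $F^*\tau$ depends on $y$ only through $y'\in\bR^2$. If $r(x)<r(y)+1$ and $|x'-y'|\geq1$ then it vanishes. The hypothesis of (ii) implies that $y\in\bB$ and that one of these two cases holds.

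For $|x|>4R$ the same two cases show that $F^*\tau=\tau(x'-y',x'')$, which we may write as $\tau(x)+d\zeta(x,y')$. Replace it there by $\chi\tau(x)+d(\chi\zeta)$, where the function $\chi(x)$ is $1$ near $|x|=4R$ and $0$ near $\star$. This extends over $x=\star$, still satisfies (ii), and has differential $\nu_0(x)=d\chi\wedge\tau$. Define $\eta_0$ symmetrically for $|x|<R+1$. The obstruction to extending it over $(S^{2n}\setminus\bB)^2$ lies in $H^{2n}_c(\bR^{4n})=0$.
\end{proof}

Form $M\cong W_{g+Nh}$ from $S^{2n}$ by replacing $b_0$ with $U_0=W_g\setminus\mathrm{int}\,D^{2n}$, and each other $b_i$ with $U_i=W_h\setminus\mathrm{int}\,D^{2n}$. Let $f_0:M\to S^{2n}$ be a smooth map taking $\mathrm{int}\,U_i$ to $\mathrm{int}\,b_i$, and equal to the identity outside a compact subset of these interiors. Put
$$K_S=f_0^{-1}(D_S),\qquad V_i=H^n(U_i),\qquad V_S=V_0\oplus\bigoplus_{i\in S}V_i.$$
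Fix a \emph{reference datum} on $M$ as follows. Its metric is unchanged outside the $U_i$, we have $\nu=f_0^*\nu_0$, the forms $\alpha(V_i)$ are supported in $\mathrm{int}\,U_i$, and $\eta=(f_0\times f_0)^*\eta_0$ outside a compact subset of $\bigcup(\mathrm{int}\,U_i)^2$. The obstruction to finding $\eta$ lies in $\bigoplus V_i\otimes V_i$. This injects into $H^{2n}(M\times M)$, where the obstruction becomes $[\Delta]-\omega-\nu_1-\nu_2=0$.

\begin{definition}
Let $E$ be an $M$-bundle whose structure group consists of diffeomorphisms supported in $\mathrm{int}\,K_S$ and acting trivially on cohomology. An \emph{$S$-admissible datum} is a datum together with a smooth map $f:E\to S^{2n}$, taking $\mathrm{int}\,K_S$ to $\mathrm{int}\,D_S$, such that
\begin{enumerate}[(i)]
\item outside a compact subset of $\mathrm{int}\,K_S$ we have $f=f_0$, and the metric, connection, and $\alpha$ are the reference ones,
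\item $\nu$, and $\alpha(V_i)$ for $i\in[N]\setminus S$, are the reference ones everywhere,
\item outside a compact subset of $(\mathrm{int}\,K_S)^2$,  the form $\eta$ is the reference one on $U_i\times U_i$ for $i\in[N]\setminus S$, and is $(f\times f)^*\eta_0$ elsewhere.
\end{enumerate}
Let $T_S$ be the simplicial set of such bundles over simplices with an $S$-admissible datum.
\end{definition}

Admissible data extend from $\partial\Delta^p$ to $\Delta^p$. For $p=0$ use the reference datum. For $p>0$ the map $f$ extends as $D_S$ is contractible, and $\alpha$ extends as in Lemma \ref{lem:extend}, using compact supports. The obstruction for $\eta$ lies in $H_c^{2n-p}((\mathrm{int}\,K_S)^2)=0$. Therefore
$$T_S\simeq B\Tor(W_{g+|S|h},D^{2n}).$$
An $S$-admissible datum is $S'$-admissible whenever $S\subset S'$, so the $T_S$ form a strictly commutative cube. There is also a map $T_\emptyset\to T^\star$, which puts $b_1,\ldots,b_N$ back in place of $U_1,\ldots,U_N$ and uses the datum of Lemma \ref{lem:sphere} on them. It is a model for the fibre of $T^\star\to B\SO(2n)$.

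The next lemma is the purpose of this construction. Normalising a propagator so as to localise the integrals is an idea of Kuperberg and Thurston \cite{KT}; what we need is to do it for all $S$ at once.

\begin{lemma}\label{lem:local}
Let $\Gamma$ be a stable graph with at most $J$ vertices and with hairs in $V_{[N]}$, and let $i\in[N]\setminus S$. Over $T_S$, the integrand of each term of $\exp(L_\xi)\iota(\Gamma)$ vanishes at every configuration having a point in $U_i$. For $S=\emptyset$ the same holds after the balls $b_i$ have been put back.
\end{lemma}
\begin{proof}
Fix such a configuration. There is an integer $2\leq s\leq J+2$ such that $\rho_i\circ f$ takes no value in $(s,s+1)$ on it. Call a vertex \emph{outer} if this value is $\geq s+1$, and \emph{inner} otherwise. The vertex $\star$ is outer, as is at least one ordinary vertex. Outer points lie in the trivialised part of the bundle, so we may speak of the degree of a form in the outer variables.

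Labels at outer vertices, and edges with both ends outer, give forms in the outer variables only. By Lemma \ref{lem:sphere} (ii) an edge with exactly one outer end has degree at least $2n-3\geq n$ in the outer variables. In particular an edge from $\star$ to an inner vertex gives zero, and we may assume there are none. Consider the number
$$(2n-1)E_2+nE_1+(\text{total degree of outer labels})-2nO,$$
where $E_j$ counts edges with $j$ outer ends and $O$ counts outer ordinary vertices. If it is positive then the integrand vanishes, as the outer variables range over a manifold of dimension $2nO$.

Our term is obtained from a term of $\iota(\Gamma)$ by collapsing subgraphs. Call a vertex of $\Gamma$ outer if its image is. Each collapsed subgraph is wholly inner or wholly outer, and $L_\xi$ has degree zero, so collapsing does not change the number. We may therefore compute it for the term of $\iota(\Gamma)$. An edge of $\Gamma$ with two outer ends contributes $2n-1$, whichever of its three replacements is used, and an edge with one outer end contributes $n$ or $2n-1$. A hair at an outer vertex contributes $n$. Thus each outer vertex of $\Gamma$ contributes at least $3(n-\frac12)-2n>0$.
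\end{proof}

Let $\cB^\st_J(V_S)$ be the subalgebra of $\cB^\st$, formed with $V_S$ in place of $V$, generated by the $\theta_j(a)$, the $w_j$, and the connected graphs with at most $J$ vertices. It contains everything of degree $\leq J$. The projections $V_{S'}\to V_S$ preserve $\omega$, so induce maps of these dg algebras. The forms $\Phi(\eps)$ and $\Phi(u_j)$ vanish on $T_S$. So does $\Phi$ of any generator having a label in $V_i$ with $i\in[N]\setminus S$: for graphs by Lemma \ref{lem:local}, and for $\theta_j(a)$ because $p_j=0$ on $U_i$. Thus $\Phi$ induces a strict map of cubes
\begin{equation}\label{eq:cube}
T_S\lra\langle\cB^\st_J(V_S)\rangle.
\end{equation}
By the last part of Lemma \ref{lem:local}, its value at $S=\emptyset$ is the restriction of the map $\Phi$ for $T^\star$.

\subsection{The signature classes}

Using a mapping cylinder we regard $T_\emptyset\to T^\star/G$ as an inclusion, and form
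$$Y=(T^\star/G)\cup_{T_\emptyset}T_{[N]}.$$
Choose a map $Y\to BG$ which classifies the monodromy on $T^\star/G$ and is constant on $T_{[N]}$, and represent the $\sigma_i$ by forms on $BG$.

\begin{lemma}\label{lem:sig}
For $4i>2n$ there is a $\GG$-invariant edgeless element $\ell_i\in\cB$ with $\ev(\ell_i)=\kappa_{\cL_i}$, whose reduction modulo $(\eps,u_j)$ lies in $\cB^\st$ and is compatible with the projections $V_{S'}\to V_S$. The resulting form $\Phi(\ell_i)$ on $Y$ is cohomologous to $\sigma_i$.
\end{lemma}
\begin{proof}
Write $[x]\in\cF$ for a single ordinary vertex labelled $x$. The differentials of a loop, an ordinary edge, and an edge to $\star$ give the congruences
\begin{align*}
[ex]&\equiv[(\textstyle\sum\omega'\omega''+2\nu)x],\\
[p_jx]&\equiv\textstyle\sum[p_j\omega'][\omega''x]+[p_j\nu][x]+[p_j][\nu x],\\
[\nu x]&\equiv x_\star-\nu_\star[x].
\end{align*}
Starting from $[\cL_i]$, use the first to remove each $e$, then the second to split off each $p_j$, and then the third to remove each $\nu$. Finally replace vertices of degree $\leq0$ by their values under $I$, which are constants. The result is a polynomial in $[p_ja]$, $[p_j]$, $(p_j)_\star$, $\nu_\star$, and stable vertices, and this defines $\ell_i$. The congruences hold in $\sK$ with $\nu=\mu-\eps/2$, so $\ev(\ell_i)=\kappa_{\cL_i}$. The dimension of $V$ enters the formula only through $\sum[\omega'\omega'']$, which only occurs multiplied by $\nu_\star$ or by some $(p_j)_\star$. This gives the compatibility with projections.

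The procedure also provides a primitive of $\int_\pi\cL_i-\Phi(\ell_i)$ on each of $T^\star/G$ and $T_{[N]}$, as a sum of one-edge integrals times edgeless factors. We claim that these agree on $T_\emptyset$. There the forms $p_j$ are supported in $K_\emptyset$, on which $\nu$, $\eta(-,\star)$, and $\alpha(V_k)$ for $k\geq1$ all vanish. So in any non-zero term the edgeless factors are $[p_j]$ or $[p_ja]$ with $a\in V_0$, and these agree. In the one-edge integral, the regions $U_k$ or $b_k$ with $k\geq1$ contribute nothing. For the second congruence this follows from Lemma \ref{lem:sphere} (i). For the other two, the integrand on such a region is pulled back from the fibre and does not have degree $2n$. This proves the claim, so $\Phi(\ell_i)$ is cohomologous on $Y$ to $\int_\pi\cL_i$.

It suffices to evaluate the latter on a stably framed closed manifold $X\to Y$. By transversality write $X=X_1\cup_{X_0}X_2$, where $X_1$, $X_0$, and $X_2$ map to $T^\star/G$, $T_\emptyset$, and $T_{[N]}$. We obtain a $W_g$-bundle $E_1\to X_1$ and an $M$-bundle $E_2\to X_2$. Their boundaries are joined by a cobordism $C\to X_0$, given by attaching trivial $n$-handles inside $b_1,\ldots,b_N$ in each fibre. The stabilised vertical tangent bundle and its connection extend over $C$, pulled back from $\partial E_1$ away from these balls and from the fibre near them. The form $\cL_i$ then vanishes on $C$ for dimension reasons. By the signature theorem and Novikov additivity,
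$$\textstyle\int_X\int_\pi\cL_i=\sign(E_1)+\sign(C)+\sign(E_2).$$
By the Leray--Hirsch theorem $H^*(C)\to H^*(\partial C)$ is injective, so $\sign(C)=0$. Likewise the form on $H^*(E_1,\partial E_1)$ is the orthogonal sum of that on $H^*(X_1,X_0;V)$ and one of signature zero, and similarly for $E_2$. Constant hyperbolic coefficients give signature zero, so the total is $\sign(X_1;V)=\sign(X;V)=\int_X\sigma_i$.
\end{proof}

Choose forms $\tau_i$ on $Y$ with $d\tau_i=\Phi(\ell_i)-\sigma_i$, and primitives $\varsigma_i$ of $\sigma_i$ on $EG$. Put
$$\cC=\cB\otimes\Lambda[t_i\mid 4i>2n],\qquad dt_i=\ell_i,$$
and define $\cC^\st$ and $\cC^\st_J(V_S)$ in the same way. Sending $t_i$ to $\tau_i+\varsigma_i$ on $T^\star$, and to $\tau_i$ on $T_{[N]}$, extends $\Phi$ and \eqref{eq:cube} to maps
$$T^\star\lra\langle\cC\rangle\qquad\text{and}\qquad T_S\lra\langle\cC^\st_J(V_S)\rangle,$$
which are compatible on $T_\emptyset$.

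\subsection{Large genus}

We use two results of Kupers and Randal-Williams, valid for $n\geq3$. First, $B\Tor(W_g,D^{2n})$ is nilpotent \cite[Theorem C]{KRW2}; it has finitely generated homotopy groups by \cite{Kup,Kreck}. The same follows for $T^\star$. Second, by \cite[Theorem A]{KRW1} and \cite[Theorem A]{KRW2}, in a range of degrees tending to infinity with $g$ its rational cohomology is generated by the classes $\int_\pi x$, for monomials $x$ in $V$, $e$, and the $p_i$. A complete set of relations in this range is
$$\textstyle\int_\pi xy=\sum(\int_\pi x\omega')(\int_\pi\omega''y),\qquad\int_\pi xe=\sum\int_\pi x\omega'\omega'',\qquad\int_\pi\cL_i=0,$$
for monomials $x,y\neq1$, where classes of degree $\leq0$ have their numerical values. These relations hold in $\sK_D/(\kappa_\cL)$, so in this range
\begin{equation}\label{eq:KRW}
\sK_D/(\kappa_\cL)\overset{\cong}\lra H^*(B\Tor(W_g,D^{2n})).
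\end{equation}

\begin{proposition}\label{prop:large}
If $h$ is large enough then, for every $S\neq\emptyset$, the map $\pi_k(T_S)\otimes\bR\to\pi_k\langle\cC^\st_J(V_S)\rangle$ is an isomorphism for $2\leq k\leq k_0+N$.
\end{proposition}
\begin{proof}
By nilpotence and \eqref{eq:KRW} it suffices to show that $H^*(\cC^\st)\cong\sK_D/(\kappa_\cL)$ in any given degree when $\dim V$ is large. The calculation is of a standard kind, cf.\ \cite{KRW1,FNW}.

In bounded degrees $\cG^\st$ is a quotient of a sum of tensor powers of $V$ with bounded exponents. So we may test with the functors $[-\otimes V^{\otimes l}]^\GG$ for bounded $l$. By the fundamental theorems of invariant theory, $[\cG^\st\otimes V^{\otimes l}]^\GG$ is a complex of stable graphs with $l$ legs, whose edges are solid or dashed. Here a dashed edge is a pair of hairs labelled by $\omega$, all loops are dashed, and two legs may be joined directly. After filtering by the number of vertices, the differential turns solid edges into dashed ones. This is acyclic for each underlying graph having a non-loop edge. Hence $H^*(\cG^\st)$ is the edgeless part modulo boundaries, with a basis given by the graphs all of whose edges are dashed loops.

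It follows that $\ev:H^*(\cB^\st)\to\sK_D$ is an isomorphism. Indeed, modulo boundaries every stable vertex is a polynomial in trivalent ones, and these satisfy \eqref{eq:assoc} with $\eps=0$, which gives an inverse.

It also follows that $[H^*(\cB^\st)\otimes V^{\otimes l}]^\GG$ is a free module over the polynomial ring on the components without legs. Such a component is $w_j$, or $\sum\theta_j(\omega')\theta_k(\omega'')$, or a stable vertex whose hairs are paired with each other or with $\theta_j$'s. By \eqref{eq:classes} these are precisely the $\kappa_c$, for monomials $c$ of degree $>2n$ in $e$ and the $p_j$ with $n/4<j<n$. All coefficients of the Hirzebruch polynomials are non-zero \cite{BB}, so the $\ell_i$ are non-zero linear combinations of these generators, in distinct degrees. They thus form a regular sequence on $H^*(\cB^\st)$, as required.
\end{proof}

\subsection{Arbitrary genus}

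Fix $h$ as in Proposition \ref{prop:large}. The fundamental groups below have finite commutator subgroups, and by $\pi_1\otimes\bR$ we mean $H_1(-;\bR)$.

\begin{proposition}\label{prop:destab}
The map $T^\star\to\langle\cC\rangle$ lands in the component of $z_0$, and $\pi_k(T^\star)\otimes\bR\to\pi_k\langle\cC\rangle$ is an isomorphism for $1\leq k\leq k_0$.
\end{proposition}
\begin{proof}
We first prove the corresponding isomorphism for $T_\emptyset\to\langle\cC^\st\rangle$.

Let $Q_i=f_0^{-1}(D_i)$ for $i\in[N]$. These are disjoint submanifolds of $K_{[N]}$, of handle dimension $n$ relative to $Q_i\cap\partial K_{[N]}$. By Goodwillie--Klein \cite[Theorem B]{GK}, the $N$-cube of spaces of embeddings of unions of the $Q_i$ in $K_{[N]}$, fixed on this part of the boundary, is $(3-2n+N(n-2))$-cartesian. By isotopy extension there are fibre sequences
$$\Diff_\partial(K_S)\lra\Diff_\partial(K_{[N]})\lra\mathrm{Emb}\Big(\bigsqcup_{i\in[N]\setminus S}Q_i,\ K_{[N]}\Big).$$
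The double loop space of $T_S$ is the loop space of $\Diff_\partial(K_S)$. By our choice of $N$, the map $T_\emptyset\to\mathrm{holim}_{S\neq\emptyset}T_S$ is therefore an isomorphism on $\pi_k$ for $2\leq k\leq k_0$.

The cube $\langle\cC^\st_J(V_S)\rangle$ has the same property. After looping it is the cube of simplicial vector spaces associated to the duals of the indecomposables. Its total fibre is computed by the generators having a label in each of $V_1,\ldots,V_N$, shifted down by $N$. By \eqref{eq:degree} these lie in degrees at least $(n-2)N-2n+3>k_0$.

The $k$th homotopy group of the homotopy limit of a punctured $N$-cube is computed, by Mayer--Vietoris sequences, from the homotopy groups of its terms in degrees $k,\ldots,k+N-1$. So Proposition \ref{prop:large} and the five lemma give the isomorphism at $S=\emptyset$ for $2\leq k\leq k_0$.

For $k=1$, Kreck \cite{Kreck} shows that $\pi_1(T_\emptyset)$ is an extension of $H^n(W_g;S\pi_n\SO(n))$ by a finite group, where $S\pi_n\SO(n)$ is the image of $\pi_n\SO(n)$ in $\pi_n\SO(n+1)$. Thus $\pi_1(T_\emptyset)\otimes\bR$ vanishes unless $n+1=4i$, in which case it is dual to the span of the classes $\int_\pi p_i\alpha(a)$. The generators of $\cC^\st$ of degree $1$ are the corresponding $\theta_i(a)$ and, for $n$ odd, $t_{(n+1)/2}$. The differential of the latter has a non-zero multiple of $w_{(n+1)/2}$ in its linear part. This gives the case $k=1$.

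Now $\langle\cC\rangle\to\langle\bR[\eps,u_i]\rangle$ is a fibration, and $T_\emptyset$ maps to its fibre $\langle\cC/(\eps,u_i)\rangle$. By Lemma \ref{lem:stable} it lands in the component of $z_0$, and restriction from this component to $\langle\cC^\st\rangle$ is a weak equivalence. On relative homotopy groups we have the map
$$\pi_k(T^\star,T_\emptyset)\cong\pi_k(B\SO(2n))\lra\pi_k\langle\bR[\eps,u_i]\rangle.$$
It is given by the Euler and Pontrjagin numbers, as $\Phi(\eps)=e_\star+d\beta_\star$ and $\beta_\star$ vanishes on $T_\emptyset$. So it becomes an isomorphism on tensoring the source with $\bR$, and the five lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\cS$ be the quotient of $\cB$ by the dg ideal generated by the elements of degree $\leq0$ in the kernel of $z_0$. This is a Sullivan algebra with a $\GG$-action, and its indecomposables are the truncation of $Q_{z_0}\cB$ to positive degrees (cf.\ \cite{BS}). So $\langle\cS\rangle\to\langle\cB\rangle$ is an equivariant weak equivalence onto the component of $z_0$. As $\sK$ is connected, $\ev$ factors through $\cS$.

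As $G$ acts freely on $T^\star$, the map $\Phi:\cB\to\Omega(T^\star)$ is equivariantly homotopic to one which factors through $\cS$. Transporting the primitives $\tau_i$ along the homotopy gives an equivariant map
\begin{equation}\label{eq:model}
\Psi:\Omega(EG)\otimes\cS\otimes\Lambda[\tau_i]\lra\Omega(T^\star),\qquad d\tau_i=\ell_i-\sigma_i.
\end{equation}
Forgetting the action and substituting $t_i=\tau_i+\varsigma_i$, the source is quasi-isomorphic to the Sullivan algebra $\cS\otimes\Lambda[t_i]$. The space $T^\star$ is nilpotent and of finite type, so by Proposition \ref{prop:destab} the map $\Psi$ is an isomorphism on cohomology in degrees $<k_0$. In these degrees, applying $\ev$ and setting $t_i=0$ defines the last map in
$$\sK/(\kappa_\cL)\lra H^*(T^\star)\cong H^*(\cS\otimes\Lambda[t_i])\lra\sK/(\kappa_\cL).$$
Lifting an element of $\sK$ to an edgeless element of $\cB$ shows that the composition is the identity. As $k_0$ was arbitrary, the first map is injective. Since $\GG$ is reductive we have $(\sK/(\kappa_\cL))^\GG=\sK^\GG/(\kappa_\cL)$. The injection of this ring into $H^*(T^\star)$ factors through its surjection onto $R^*(W_g,\star)/(\kappa_\cL)$, which is therefore an isomorphism.

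Fixing a disc amounts to passing to the oriented frame bundle at $\star$. On both sides of \eqref{eq:model} this adjoins exterior generators with differentials $\eps$ and $u_i$. Sending these to zero, the same argument applies to $\sK_D$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}: Monodromy}\label{sec:B}

Let $n$ be odd, and extend scalars to $\bC$. Regard the $\lambda_j$ as polynomials in the $\sigma_i$, and put
$$\mathsf{L}=\bC[\sigma_i]/(\lambda_j\mid j\geq\max(g,1)).$$
This is the tautological ring of the moduli space $\cA_g$ of principally polarised abelian varieties \cite{vdG}. We need a cochain-level form of the tautological projection of Canning, Molcho, Oprea, and Pandharipande \cite{CMOP}.

\begin{lemma}\label{lem:project}
In the derived category of $\bC[\sigma_i]$-modules there is a map $\Omega(BG)\to\mathsf{L}$ sending $1$ to $1$.
\end{lemma}
\begin{proof}
We may assume $g\geq1$. The group $G$ contains the level $4$ subgroup of $\mathrm{Sp}_{2g}(\mathbb{Z})$ \cite{Kreck}, whose classifying space is a smooth variety $U$, finite over $\cA_g$. Choose a smooth projective compactification $\overline{U}$, with simple normal crossings boundary, which maps to a toroidal compactification of $\cA_g$. The Hodge bundle, and so the $\sigma_i$, extend to $\overline U$.

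By Morgan \cite{Morgan}, $\Omega(U)$ is quasi-isomorphic as a dg algebra to the Gysin complex $\bigoplus_sH^{*-s}(\partial^{(s)})$, compatibly with the maps from $H^*(\overline U)$ to their cohomology. Here $\partial^{(s)}$ is the disjoint union of the $s$-fold intersections of boundary divisors. Projection to $s=0$ maps this dg algebra to the quotient $H$ of $H^*(\overline U)$ by the classes pushed forward from the boundary. Homotopy classes of maps out of $\bC[\sigma_i]$ are determined by their effect on cohomology, so we obtain a derived map of $\bC[\sigma_i]$-modules $\Omega(BG)\to\Omega(U)\to H$.

The class $\lambda_g$ vanishes on the boundary \cite{CMOP} and has square zero. So
$$x\longmapsto\Big(y\mapsto\int_{\overline U}xy\lambda_g\Big)$$
is a well-defined module map from $H$ to the dual of $\mathsf{L}$. The pairing $\int_{\overline U}xy\lambda_g$ on $\mathsf{L}$ is perfect \cite{vdG,CMOP}, and identifies this dual with $\mathsf{L}$ so that $1$ maps to $1$.
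\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Both sides of \eqref{eq:model} are complexes of $G$-modules with no higher cohomology. This holds for forms on a free $G$-space with values in a finite-dimensional representation, and passes to direct sums because $G$ is of type $FP_\infty$. Taking invariants therefore gives a map to $\Omega(T^\star/G)$ which is an isomorphism on cohomology in degrees $<k_0-1$.

As $\GG$ is reductive and the $\ell_i$ are invariant, the source of this map contains $\Omega(BG)\otimes\cS^\GG\otimes\Lambda[\tau_i]$ as a direct summand. Project to it and apply $\ev$. We arrive in the Koszul complex
$$\Omega(BG)\otimes\sK^\GG\otimes\Lambda[\tau_i]\simeq\Omega(BG)\otimes^{\mathbb{L}}_{\bC[\sigma_i]}\sK^\GG,$$
where $\sigma_i$ acts on $\sK^\GG$ as $\kappa_{\cL_i}$. Lemma \ref{lem:project} now gives, in degrees $<k_0-1$, a map
$$H^*(B\Diff^+(W_g,\star))\lra\mathsf{L}\otimes_{\bC[\sigma_i]}\sK^\GG=\sK^\GG/(\lambda_j\mid j\geq\max(g,1)).$$
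Each $x\in\sK^\GG$ lifts to an invariant edgeless element of $\cB$, so this map sends the tautological class of $x$ to the residue class of $x$. As $k_0$ was arbitrary, the surjection from $\sK^\GG/(\lambda_j\mid j\geq\max(g,1))$ onto $R^*(W_g,\star)$ is injective. The case of a disc follows by adjoining exterior generators as before.
\end{proof}

\begin{thebibliography}{GGRW17}

\bibitem[Ati69]{Atiyah} M.~F. Atiyah, \emph{The signature of fibre-bundles}, Global Analysis, Univ. Tokyo Press, 1969.

\bibitem[Bar23]{Bar} D.~Baraglia, \emph{Tautological classes of definite 4-manifolds}, Geom. Topol. \textbf{27} (2023).

\bibitem[BB18]{BB} A.~Berglund and J.~Bergstr\"om, \emph{Hirzebruch $L$-polynomials and multiple zeta values}, Math. Ann. \textbf{372} (2018).

\bibitem[BC98]{BC} R.~Bott and A.~S. Cattaneo, \emph{Integral invariants of 3-manifolds}, J. Differential Geom. \textbf{48} (1998).

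\bibitem[BS97]{BS} E.~H. Brown and R.~H. Szczarba, \emph{On the rational homotopy type of function spaces}, Trans. Amer. Math. Soc. \textbf{349} (1997).

\bibitem[CDIW18]{CDIW} R.~Campos, J.~Ducoulombier, N.~Idrissi, and T.~Willwacher, \emph{A model for framed configuration spaces of points}, arXiv:1807.08319.

\bibitem[CGV05]{CGV} J.~Conant, F.~Gerlits, and K.~Vogtmann, \emph{Cut vertices in commutative graphs}, Q. J. Math. \textbf{56} (2005).

\bibitem[CMOP24]{CMOP} S.~Canning, S.~Molcho, D.~Oprea, and R.~Pandharipande, \emph{Tautological projection for cycles on the moduli space of abelian varieties}, arXiv:2401.15768.

\bibitem[CW23]{CW} R.~Campos and T.~Willwacher, \emph{A model for configuration spaces of points}, Algebr. Geom. Topol. \textbf{23} (2023).

\bibitem[FNW23]{FNW} M.~Felder, F.~Naef, and T.~Willwacher, \emph{Stable cohomology of graph complexes}, Selecta Math. \textbf{29} (2023).

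\bibitem[GGRW17]{GGRW} S.~Galatius, I.~Grigoriev, and O.~Randal-Williams, \emph{Tautological rings for high-dimensional manifolds}, Compos. Math. \textbf{153} (2017).

\bibitem[GK15]{GK} T.~G. Goodwillie and J.~R. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. \textbf{8} (2015).

\bibitem[Gri17]{Gri} I.~Grigoriev, \emph{Relations among characteristic classes of manifold bundles}, Geom. Topol. \textbf{21} (2017).

\bibitem[Kon94]{Kon} M.~Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol.~II, Birkh\"auser, 1994.

\bibitem[Kre79]{Kreck} M.~Kreck, \emph{Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds}, Lecture Notes in Math. 763, Springer, 1979.

\bibitem[KRW20a]{KRW1} A.~Kupers and O.~Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math. Pi \textbf{8} (2020).

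\bibitem[KRW20b]{KRW2} A.~Kupers and O.~Randal-Williams, \emph{The cohomology of Torelli groups is algebraic}, Forum Math. Sigma \textbf{8} (2020).

\bibitem[KT99]{KT} G.~Kuperberg and D.~P. Thurston, \emph{Perturbative 3-manifold invariants by cut-and-paste topology}, arXiv:math/9912167.

\bibitem[Kup19]{Kup} A.~Kupers, \emph{Some finiteness results for groups of automorphisms of manifolds}, Geom. Topol. \textbf{23} (2019).

\bibitem[KW17]{KW} A.~Khoroshkin and T.~Willwacher, \emph{Real models for the framed little $n$-disks operads}, arXiv:1705.08108.

\bibitem[Mey72]{Meyer} W.~Meyer, \emph{Die Signatur von lokalen Koeffizientensystemen und Faserb\"undeln}, Bonn. Math. Schr. \textbf{53} (1972).

\bibitem[Mor78]{Morgan} J.~W. Morgan, \emph{The algebraic topology of smooth algebraic varieties}, Publ. Math. IH\'ES \textbf{48} (1978).

\bibitem[Mor05]{Morita} S.~Morita, \emph{Cohomological structure of the mapping class group and beyond}, arXiv:math/0507308.

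\bibitem[Pri23]{Prigge} N.~Prigge, \emph{Tautological rings of fake quaternionic spaces}, arXiv:2304.13825.

\bibitem[RW18]{RWPhen} O.~Randal-Williams, \emph{Some phenomena in tautological rings of manifolds}, Selecta Math. \textbf{24} (2018).

\bibitem[RW20]{RWStab} O.~Randal-Williams, \emph{Tautological rings and stabilisation}, arXiv:2006.13050.

\bibitem[vdG99]{vdG} G.~van der Geer, \emph{Cycles on the moduli space of abelian varieties}, Moduli of curves and abelian varieties, Vieweg, 1999.

\bibitem[Wil15]{Wil} T.~Willwacher, \emph{M.~Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. \textbf{200} (2015).

\end{thebibliography}

\end{document}
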